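\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Theta-function formulas for determinants of Hankel operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute exactly the Fredholm determinants of three positive Hankel
operators. They have the same spectra as the density operators of the three
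maximally supersymmetric ABJ(M) theories. One of them also has the spectrum of
the inverse of the quantized mirror curve of local
${\mathbb P}^1\times{\mathbb P}^1$ at $\hbar=2\pi$. Each determinant is a theta
function multiplied by the exponential of an explicit $q$-series. This proves,
together with the normalizing constants, formulas conjectured by Codesido,
Grassi and Mari\~no and by Grassi, Hatsuda and Mari\~no. We start from
Yafaev's quasi-diagonalization $H={\sf L}^*\Sigma{\sf L}$, where ${\sf L}$ is
the Laplace transform. It turns the eigenvalue problem into a scalar
Riemann--Hilbert problem on a torus.
\end{abstract}

\maketitle

\section{Introduction}

{\bf 1.1.}
Let $\rho$ be the integral operator in $L^2(\R)$ with kernel
\begin{equation}
\rho(x,y)=\frac{S(e^x)^{1/2}S(e^y)^{1/2}}{4\pi\cosh((x-y)/2)},
\label{eq:rho}
\end{equation}
where $S$ is one of the functions
\[
{\rm I.}\ \ S(\lambda)=\frac{\lambda}{1+\lambda^2},\qquad
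{\rm II.}\ \ S(\lambda)=\frac{\lambda}{(1+\lambda)^2},\qquad
{\rm III.}\ \ S(\lambda)=\frac{\lambda^{1/2}}{1+\lambda}.
\]
The Taylor coefficients of $\det(1+\kappa\rho)$ are the normalized partition
functions on the three-sphere of the Chern--Simons-matter theories with gauge
groups $U(N)_2\times U(N)_{-2}$, $U(N)_2\times U(N+1)_{-2}$ and
$U(N)_1\times U(N)_{-1}$, respectively \cite{MP,CGM}. These are the ABJ(M)
theories with maximal supersymmetry. Moreover, it is shown in \cite{KMZ} that in
case II the operator $\rho$ is unitarily equivalent to the inverse of
\[
e^{\sf x}+e^{-\sf x}+e^{\sf y}+e^{-\sf y},\qquad [{\sf x},{\sf y}]=2\pi i,
\]
the quantized mirror curve of local ${\mathbb P}^1\times{\mathbb P}^1$.

Codesido, Grassi and Mari\~no \cite{CGM} conjectured closed formulas for these
three determinants. Grassi, Hatsuda and Mari\~no \cite{GHM} then proposed a
general correspondence between topological strings and spectral theory. Case II
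is one of its basic examples. Our aim is to prove the three formulas.

\medskip

{\bf 1.2.}
We attach to the three cases the following constants:
\[
\begin{array}{c|cccc}
 &\ep&d&B&A\\ \hline
{\rm I}&-1&1&1/4&-\zeta(3)/(2\pi^2)\\
{\rm II}&1&1&0&\frac12\ln2-\zeta(3)/(2\pi^2)\\
{\rm III}&-1&2&3/8&\frac14\ln2-\zeta(3)/(8\pi^2)
\end{array}
\]
Let $\Re t>0$ and $q=e^{-t}$. We write $\theta_2(q)$, $\theta_3(q)$,
$\theta_4(q)$ for the Jacobi theta constants, with $q^{1/4}=e^{-t/4}$, and
$\chi(n)=\sin(\pi n/2)$. The spectral parameter $\kappa$ is uniformized by
\begin{equation}
X_\ep(t)=\frac{4\theta_3(\ep q)^2}{\theta_2(q)^2},\qquad
\mu(t)=\frac1d\ln X_\ep(t),\qquad \kappa(t)=e^{\mu(t)}.
\label{eq:kappa}
\end{equation}
All logarithms of theta constants are taken to be real for $t>0$. Put
\begin{align}
F_\ep(t)&=\frac{t^2}4-2\sum_{n=1}^\infty\chi(n)\Li_2(\ep q^n),
\label{eq:F}\\
G_\ep(t)&=\frac{t^3}{24\pi^2}
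-\frac1{2\pi^2}\int_t^{t+\infty}\Big(F_\ep'(u)^2-\frac{u^2}4\Big)du,
\label{eq:G}
\end{align}
and
\begin{equation}
\xi(t)=\frac{F_\ep(t)}{d\pi^2}+B-\frac d3,\qquad
J(t)=A+B\mu(t)+\frac{G_\ep(t)}{d^2}-\ln\theta_4(q^2).
\label{eq:J}
\end{equation}
Finally, let $\vartheta(\xi,t)=\sum_{n\in\Z}e^{-2n^2t+2\pi in\xi}$.

\begin{theorem}\label{main}
In each of the cases {\rm I, II, III} and for all $t$ with $\Re t>0$,
\begin{equation}
\det\big(1+\kappa(t)\rho\big)=\sum_{n\in\Z}e^{J(t+4\pi idn)}
=e^{J(t)}\vartheta(\xi(t),t).
\label{eq:main}
\end{equation}
The positive eigenvalues of $\rho$ are simple. They are the numbers
$\kappa(t_n)^{-1}$, $n=0,1,\ldots$, where $t_n$ is the unique positive solution
of the equation $\xi(t_n)=n+1/2$.
\end{theorem}

The function $\kappa(t)$ omits only finitely many complex values, so that
\eqref{eq:main} describes the determinant in the whole plane.

\medskip

{\bf 1.3.}
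Let us translate \eqref{eq:main} into the language of \cite{CGM,GHM}. The shift
$t\mapsto t+4\pi idn$ is the shift $\mu\mapsto\mu+2\pi in$ of the chemical
potential, and $J$ is the modified grand potential. The function
$\ell=F_\ep'(t)$ is the mirror map:
\[
d\ell/d\ln X_\ep={}_2F_1(1/2,1/2;1;16\ep X_\ep^{-2}).
\]
The genus zero free energy ${\mathcal F}(\ell)=\ell^3/3+O(e^{-2\ell})$ is
determined by ${\mathcal F}''(\ell)=t$, and
\begin{align*}
F_\ep&=\ell{\mathcal F}''-{\mathcal F}',\qquad
\pi^2G_\ep={\mathcal F}-\ell{\mathcal F}'+\tfrac12\ell^2{\mathcal F}'',\\
-\ln\theta_4(q^2)&=-\tfrac12\ln(d\ell/d\ln X_\ep)
-\tfrac18\ln(1-16\ep X_\ep^{-2}).
\end{align*}
The last expression is the contribution of the two genus one free energies,
the standard one and the Nekrasov--Shatashvili one. For instance, in case I,
\begin{multline*}
J=\frac{\mu^3}{3\pi^2}+\frac\mu4-\frac{\zeta(3)}{2\pi^2}
+\frac{4\mu^2+2\mu+1}{\pi^2}e^{-2\mu}\\
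+\Big(2-\frac{52\mu^2+\mu+9/4}{2\pi^2}\Big)e^{-4\mu}+\cdots,
\end{multline*}
which is the series found by Hatsuda, Moriyama and Okuyama \cite{HMO}. The
sum over shifts of $\mu$ also goes back to \cite{HMO}, and the description of
$J$ by the refined topological string is due to \cite{HMMO}. The proofs below
do not use this dictionary.

Several related facts are known. The inverses of many quantized mirror curves
are of trace class, and their eigenvalues obey a Weyl law \cite{KM,LST}. A
scaling limit of the correspondence was established in \cite{BGT} by means of
the Painlev\'e~III equation. For $\hbar=2\pi$, Mari\~no and Zakany \cite{MZ}
expressed eigenfunctions through Abelian integrals. The closest rigorous work
known to us is that of Doran, Kerr and Sinha Babu \cite{DKS}. For curves of
genus one they relate the spectrum to the zeros of a higher normal function,
and in case II our description of the eigenvalues overlaps with their result.
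The main novelty here is the identity \eqref{eq:main} for the determinant
itself, of which we know no earlier proof. We make no claim about other values
of $\hbar$ or other mirror curves.

\medskip

{\bf 1.4.}
Our starting point is the quasi-diagonalization of Hankel operators due to
Yafaev \cite{Y}. A Hankel operator in $L^2(\R_+)$ is written as
$H={\sf L}^*\Sigma{\sf L}$, where ${\sf L}$ is the Laplace transform and
$\Sigma$ is multiplication by the {\it sigma-function} $\sigma(\lambda)$. The
Mellin transform then turns $H$ into a pseudo-differential operator with a
factorized amplitude. We read this construction backwards: \eqref{eq:rho}
corresponds to the Hankel operator with $\sigma=S/(2\pi)$.

The advantage is that the Laplace transform of an eigenfunction of $H$ is
analytic in the plane cut along $\R_-$, with a jump prescribed by $\sigma$. For
our three sigma-functions the monodromy around the origin is rational.
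Diagonalizing it, we obtain a scalar problem on a torus, and Abel's theorem gives
a {\it necessary} condition on the eigenvalues. Difference equations for kernels
of the form \eqref{eq:rho} were used in \cite{TW}. The reduction to a spectral
curve is a familiar device, see for example \cite{IJK}. The modular form of the
mirror map is that of \cite{RV}.

Independently of this, we show that the right-hand side of \eqref{eq:main} is an
entire function of $\kappa$, and we find all its zeros. Its derivative at
$\kappa=0$ turns out to be $\Tr H$. Since $\sigma\geq0$, and hence $H\geq0$,
this forces every zero to come from an eigenvalue. In particular, no
eigenfunctions have to be constructed.

\medskip

{\bf 1.5.}
Eigenfunctions of $H$ are studied in Section~2, and the necessary condition is
derived in Section~3. Section~4 deals with the right-hand side of
\eqref{eq:main}. The two parts are combined in Section~5. The integral that
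produces $\zeta(3)$ is evaluated in the Appendix.

For a modulus $k\in(0,1)$, the symbols $k'$, $K$, $K'$, $\sn$, $\cn$, $\dn$ have
their usual meaning \cite{WW}. If $t=\pi K'/K$, then $2K/\pi=\theta_3(q)^2$ and
\begin{equation}
X_+(t)=4/k,\qquad X_-(t)=4k'/k.
\label{eq:Xk}
\end{equation}
Thus, as $t$ runs over $\R_+$, the function $X_+$ increases from $4$ to
$\infty$ and $X_-$ increases from $0$ to $\infty$.

\section{Eigenfunctions and the sigma-function}

In this section we pass from $\rho$ to a Hankel operator and continue the
Laplace transforms of its eigenfunctions analytically.

\medskip

{\bf 2.1.}
Besides case III, we consider the family
\[
S_a(\lambda)=\lambda(\lambda^2+2a\lambda+1)^{-1},\qquad 0\leq a\leq1,
\]
which joins case I ($a=0$) to case II ($a=1$). Let
$({\sf L}u)(\lambda)=\int_0^\infty e^{-\lambda r}u(r)dr$, and let $\Sigma$ be
multiplication by $\sigma=S/(2\pi)$. Then $H={\sf L}^*\Sigma{\sf L}$ is the
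Hankel operator with kernel $h(r+r')$, where $h={\sf L}\sigma$. Recall that
$\|{\sf L}\|^2=\pi$ in $L^2(\R_+)$ and that ${\sf L}{\sf L}^*$ has kernel
$(\lambda+\lambda')^{-1}$.

The operator $T=\Sigma^{1/2}{\sf L}$ is Hilbert--Schmidt, and $H=T^*T$. The
unitary substitution $\lambda=e^x$ transforms $TT^*$ into $\rho$. This gives the
following special case of the construction in \cite[Section~4]{Y}.

\begin{proposition}\label{HH}
The operators $H$ and $\rho$ are nonnegative and of trace class. They have the
same nonzero eigenvalues, with multiplicities, and
\[
\|H\|\leq\frac12\sup S,\qquad
\Tr H=\frac1{4\pi}\int_0^\infty\frac{S(\lambda)}\lambda d\lambda .
\]
In the cases {\rm I, II, III} the trace equals $1/8$, $1/(4\pi)$, $1/4$,
respectively.
\end{proposition}

{\bf 2.2.}
Put $\theta_*=\pi/2$ if $S=S_a$ and $\theta_*=\pi$ in case III. The function $S$
is analytic for $|\arg\lambda|<\theta_*$. In every smaller sector it is bounded
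by $C\min(|\lambda|^{1/2},|\lambda|^{-1/2})$.

\begin{lemma}\label{cont}
Let $Hu=\kappa^{-1}u$, where $\kappa>0$ and $u\neq0$. Then
$\phi(x)=({\sf L}u)(e^x)$ extends to a nonzero meromorphic function on $\C$
satisfying
\begin{equation}
\phi(x+i\pi)-\phi(x-i\pi)=-i\kappa S(e^x)\phi(x).
\label{eq:diff}
\end{equation}
It is analytic for $|\Im x|<\pi+\theta_*$, and
$|\phi(x)|\leq C(1+|e^x|)^{-1}$ in every narrower strip.
\end{lemma}

\begin{proof}
The function $f={\sf L}u$ is nonzero, $|f(\lambda)|\leq C\lambda^{-1/2}$ and
\begin{equation}
f(z)=\frac\kappa{2\pi}\int_0^\infty
\frac{S(\lambda)f(\lambda)}{z+\lambda}d\lambda,\qquad\Re z>0.
\label{eq:St}
\end{equation}
We have $|Sf|\leq C\lambda^{-\alpha}$ for all $\alpha\in[0,1]$. Hence
\eqref{eq:St} yields $|f|\leq C\lambda^{-\alpha}$ for $\alpha=1/4$ and
$\alpha=3/4$, so that $(1+\lambda^{-1})Sf\in L^1(\R_+)$. Therefore
\eqref{eq:St} continues $f$ to the sector $|\arg z|<\pi$, and
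$|f(z)|\leq C(1+|z|)^{-1}$ in smaller sectors.

We may now turn the ray of integration through any angle
$\theta\in(-\theta_*,\theta_*)$. This gives the continuation and the same bound
for $|\arg z-\theta|<\pi$. For real $x$, equation \eqref{eq:diff} is the
Sokhotski--Plemelj formula for \eqref{eq:St}. Since $S(e^x)$ is meromorphic, it
continues $\phi$ to the whole plane.
\end{proof}

The next assertion is known for positive Hankel operators \cite{MPT}. We give
the short proof for our case.

\begin{lemma}\label{simple}
The positive eigenvalues of $H$ are simple.
\end{lemma}

\begin{proof}
If $\kappa^{-1}$ is multiple, we can choose $f\neq0$ in \eqref{eq:St} so that
$\int_0^\infty Sf\,d\lambda=0$. Then the bounded function $g(z)=zf(z)$ satisfies
\eqref{eq:St} with $-\kappa$ in place of $\kappa$. This equation shows that
$g(\lambda)=O(\lambda^{-1/2})$. So $\sigma^{1/2}g\in L^2(\R_+)$ is an
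eigenvector of $TT^*\geq0$ with the eigenvalue $-\kappa^{-1}$, which is
impossible.
\end{proof}

\section{A quantization condition}

Here we deduce from \eqref{eq:diff} an equation for the eigenvalues.

\medskip

{\bf 3.1.}
We need a form of Abel's theorem. Let $\Lambda\subset\C$ be a lattice, and let
$\Gamma$ be a finite union of oriented closed segments that are disjoint in
$\C/\Lambda$. Let $W$ be a smooth function on $\Gamma$. Choose finitely many
points $v_j$, distinct modulo $\Lambda$, comprising the endpoints of $\Gamma$
and some points off $\Gamma$. We put $\delta_j=\Im W(v_j)/(2\pi)$ at terminal
points, $\delta_j=-\Im W(v_j)/(2\pi)$ at initial points and $\delta_j=0$ at the
other points.

\begin{lemma}\label{Abel}
Let $\Psi\not\equiv0$ be analytic on $\C/\Lambda$ away from $\Gamma$ and the
points $v_j$. Suppose that its continuous boundary values on the open segments
satisfy $\Psi_{\rm left}=e^W\Psi_{\rm right}$ and that
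$\Psi(v)=O(|v-v_j|^{m_j+\delta_j})$ as $v\to v_j$, where $m_j\in\Z$ and
$\sum m_j=0$. Then
\[
R:=\sum_jm_jv_j+\frac1{2\pi i}\int_\Gamma W(v)dv\in\Lambda.
\]
\end{lemma}

\begin{proof}
Let $\sigma_\Lambda$, $\zeta_\Lambda$ be the Weierstrass functions, and put
\[
E(v)=\exp\Big(\frac1{2\pi i}\int_\Gamma W(v')\zeta_\Lambda(v'-v)dv'\Big)
\prod_j\sigma_\Lambda(v-v_j)^{m_j}.
\]
This function has the same jumps as $\Psi$, and
$|E(v)|\asymp|v-v_j|^{m_j+\delta_j}$ near $v_j$. So $g=\Psi/E$ is entire. For a
basis $\omega_1,\omega_2$ of $\Lambda$ with quasi-periods $\eta_1,\eta_2$, we
have $g(v+\omega_l)=e^{\eta_lR}g(v)$. Thus $g'/g$ is an elliptic function whose
poles are simple with positive residues, and hence it is a constant $c$. It
follows that $c\omega_l-\eta_lR\in2\pi i\Z$ for $l=1,2$. Eliminating $c$ by
Legendre's relation, we get $R\in\Lambda$.
\end{proof}

{\bf 3.2.}
Given $a\in[0,1]$ and $X>4a$, define $k\in(0,1)$ by
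$16k^{-2}=X^2+16(1-a^2)$. On the torus $\C/\Lambda$ with
$\Lambda=4K\Z+4iK'\Z$, consider the functions
\[
Z=\cn v+i\sn v,\qquad\nu=4k^{-1}\dn v,\qquad w=\frac{\nu+X}{\nu-X}.
\]
They satisfy $Z+Z^{-1}=2\cn v$ and
\begin{equation}
\nu^2-X^2=16(\cn^2v-a^2).
\label{eq:curve}
\end{equation}
The function $Z$ has degree two. Its poles are $-iK'$ and $2K+3iK'$, and its
zeros are $iK'$ and $2K+iK'$. The involution $v\mapsto v^*=2K+2iK'-v$ preserves
$Z$ and changes the sign of $\nu$.

The set where $0\leq Z\leq\infty$ is the union $\Gamma$ of two segments. The
segment $\Gamma_1$ goes from $-iK'$ to $iK'$, and $\Gamma_2=\Gamma_1^*$ goes
from $2K+3iK'$ to $2K+iK'$. On both of them $Z$ decreases from $\infty$ to $0$,
and $\nu>0$ on $\Gamma_1$. Off $\Gamma$ we set
\[
y=\ln Z,\qquad0<\Im y<2\pi.
\]
Then $\Im y=2\pi$ on the left side of $\Gamma$, and $\Im y=0$ on its right side.

Let
\begin{equation}
I=\int_{-K'}^{K'}\ln w(i\eta)d\eta
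=\frac4k\int_{-\infty}^\infty\ln\frac{(\nu+X)^2}{16(\cosh^2y-a^2)}\,
\frac{dy}\nu,
\label{eq:I}
\end{equation}
where $\nu=(X^2+16\cosh^2y-16a^2)^{1/2}$ in the last integral. By dominated
convergence, $I$ is continuous in $(X,a)$. It stays bounded as $X\to4$ for
$a=1$, and it tends to zero as $X\to0$ for $a=0$. For $a<1$, the function
$\ln w$ is real and smooth on $\Gamma$ and vanishes at the endpoints. Since both
$\ln w$ and $dv$ change sign under the involution,
\begin{equation}
\frac1{2\pi i}\int_\Gamma\ln w\,dv=\frac I\pi.
\label{eq:I2}
\end{equation}

\medskip

{\bf 3.3.}
We begin with the rational sigma-functions. If $\kappa^{-1}$ is an eigenvalue
for $S=S_a$, then $\kappa\geq4(1+a)$ by Proposition~\ref{HH}. So we can take
$X=\kappa$. Define $v_0\in[0,K]$ by $\cn v_0=a$.

\begin{lemma}\label{Q1}
If $\kappa^{-1}>0$ is an eigenvalue of $H$ for $S=S_a$, then
$2v_0+I/\pi\in4K\Z$.
\end{lemma}

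\begin{proof}
Suppose first that $a<1$. Put $x=y-i\pi$ and
\[
\Psi=2\phi(x\mp i\pi)-i(\nu\pm\kappa)S(e^x)\phi(x)\qquad
\text{for }\pm\Im x>0.
\]
By \eqref{eq:diff}, the two expressions agree for real $x$. The values of $\Psi$
at $v$ and $v^*$ differ by $-2i\nu S(e^x)\phi(x)$, so $\Psi\not\equiv0$.

At a point of $\Gamma$ where $Z=\lambda=e^b$, equation \eqref{eq:diff} gives
\begin{align*}
\Psi_{\rm left}-w\Psi_{\rm right}
&=2(1-w)\phi(b)-i(\nu+\kappa)S(-\lambda)\big(\phi(b+i\pi)-\phi(b-i\pi)\big)\\
&=-\kappa\Big(\frac4{\nu-\kappa}+(\nu+\kappa)S(\lambda)S(-\lambda)\Big)\phi(b).
\end{align*}
This is zero because $S(\lambda)S(-\lambda)=-4(\nu^2-\kappa^2)^{-1}$ according
to \eqref{eq:curve}.

The function $S(e^x)=(2a-2\cn v)^{-1}$ has simple poles at $\pm v_0$, where
$\nu=\kappa$, and at $(\pm v_0)^*$, where $\nu=-\kappa$. Since $\Im x>0$ exactly
when $\Im Z<0$, the factor $\nu\pm\kappa$ cancels the poles at $v_0$ and
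$(-v_0)^*$. So we take $m_j=-1$ at $-v_0$ and $v_0^*$. Near the endpoints of
$\Gamma$ the product $\nu S(e^x)$ is bounded. By Lemma~\ref{cont} we may
therefore take $m_j=1$ at the two poles of $Z$ and $m_j=0$ at its zeros. Thus
$\sum m_j=0$ and
\[
\sum m_jv_j=(2K+2iK')-(2K+2iK'-2v_0)=2v_0.
\]
Lemma~\ref{Abel} with $W=\ln w$ and \eqref{eq:I2} show that the real number
$2v_0+I/\pi$ belongs to $\Lambda$.

As $a\to1$, the operators $H$ converge in norm. Hence every positive eigenvalue
for $a=1$ is a limit of eigenvalues for $a<1$. The condition passes to the limit
because $v_0$, $K$ and $I$ are continuous.
\end{proof}

In case III we take $a=0$ and $X=\kappa^2$.

\begin{lemma}\label{Q2}
If $\kappa^{-1}>0$ is an eigenvalue of $H$ in case {\rm III}, then
$K+I/(2\pi)\in4K\Z$.
\end{lemma}

\begin{proof}
Now $S(e^x)=(2\cosh(x/2))^{-1}$ changes sign under the shift
$x\mapsto x+2\pi i$. Add equations \eqref{eq:diff} at $x$ and $x+2\pi i$, and
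then use \eqref{eq:diff} at $x+i\pi$. This yields
\begin{equation}
\phi(x+3i\pi)-\phi(x-i\pi)=\frac{\kappa^2}{2i\sinh x}\phi(x+i\pi).
\label{eq:diff2}
\end{equation}
Put $x=y-i\pi/2$, so that $i\sinh x=\cn v$, and let
\[
w_1=\frac{\nu+X}{4\cn v},\qquad w_1^{-1}=\frac{\nu-X}{4\cn v}.
\]
Then $w_1^2=w$, and the coefficient in \eqref{eq:diff2} equals $w_1-w_1^{-1}$.
Consequently, the function
\begin{align*}
\Psi&=\phi(x+i\pi)+w_1^{-1}\phi(x-i\pi)\\
&=(1+w_1^{-1})\phi(x-i\pi)-i\kappa S(e^x)\phi(x)
\end{align*}
satisfies $\Psi_{\rm left}=w_1\Psi_{\rm right}$. Comparing its values at $v$ and
$v^*$, we see that $\Psi\not\equiv0$.

In the second expression, $\phi$ is evaluated only in the strip
$|\Im x|\leq3\pi/2$, where the bound of Lemma~\ref{cont} holds. Poles can come
only from $S(e^x)$, at $Z=-i$, and from $w_1^{-1}$. They are at most simple and
lie at $-K$, $K+2iK'$ and $3K+2iK'$. At these three points we take $m_j=-1$.

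We have $w_1>0$ on $\Gamma_1$ and $w_1<0$ on $\Gamma_2$. So we set
$W=\frac12\ln w$ on $\Gamma_1$ and $W=\frac12\ln w+i\pi$ on $\Gamma_2$. At the
endpoints of $\Gamma_1$ we take $m_j=1$ for $Z=\infty$ and $m_j=0$ for $Z=0$,
as before. At the endpoints of $\Gamma_2$ the factor $1+w_1^{-1}$ vanishes.
Hence $\Psi=O(|Z|^{-3/2})$ at its initial point $2K+3iK'$, where
$\delta_j=-1/2$, and $\Psi=O(|Z|^{1/2})$ at its terminal point, where
$\delta_j=1/2$. We take $m_j=2$ and $m_j=0$ there, respectively. Then
$\sum m_j=0$ and
\begin{align*}
\sum m_jv_j&=-iK'+2(2K+3iK')-(3K+4iK')=K+iK',\\
\frac1{2\pi i}\int_\Gamma Wdv&=\frac I{2\pi}-iK'.
\end{align*}
It remains to apply Lemma~\ref{Abel}.
\end{proof}

{\bf 3.4.}
Let us evaluate $I$ for $a=1$, $\ep=1$ and for $a=0$, $\ep=-1$. Put
$t=\pi K'/K$. Then $X=X_\ep(t)$ by \eqref{eq:Xk}. In the first case
$w=(\dn v+1)/(\dn v-1)$, and in the second $w=(\dn v+k')/(\dn v-k')$. With
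$p=e^{i\pi v/K}$ we have
\begin{equation}
w=\frac p{q(1-\ep p)^2}\prod_{j=1}^\infty
\big((1-\ep q^{2j}p)(1-\ep q^{2j}/p)\big)^{2(-1)^{j-1}}.
\label{eq:prod}
\end{equation}
Indeed, both sides turn into their reciprocals under the change
$p\mapsto q^2p$. They have the same zeros and poles, and they equal $1$ at
$p=q$.

Since $w$ is even, $I=(2K/\pi)\int_q^1p^{-1}\ln w\,dp$. Integrating the
logarithm of \eqref{eq:prod} term by term, we find that the last integral equals
\[
\frac{t^2}2+2\Li_2(\ep)-2\Li_2(\ep q)
-2\sum_{j=1}^\infty(-1)^{j-1}
\big(\Li_2(\ep q^{2j-1})-\Li_2(\ep q^{2j+1})\big).
\]
This is $2F_\ep(t)+2\Li_2(\ep)$, whence
\begin{equation}
F_\ep(t)+\Li_2(\ep)=\frac{\pi I}{4K}=\frac{tI}{4K'}.
\label{eq:FI}
\end{equation}
Recall that $\Li_2(1)=\pi^2/6$ and $\Li_2(-1)=-\pi^2/12$. Also $v_0=K$ in case I
and $v_0=0$ in case II. Dividing the expressions in Lemmas~\ref{Q1} and \ref{Q2}
by $4K$, we obtain $\xi(t)+1/2$ in all three cases. We have proved the
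following.

\begin{proposition}\label{quant}
In the cases {\rm I, II, III}, every positive eigenvalue of $H$ has the form
$\kappa(t)^{-1}$, where $t>0$ and $\xi(t)\in1/2+\Z$.
\end{proposition}

\section{An entire function}

In this section we study the function $\Theta=e^{J(t)}\vartheta(\xi(t),t)$. No
operators are involved.

\medskip

{\bf 4.1.}
Let $j\in\Z$ and $\ep'=(-1)^j\ep$. Since $\chi$ is supported on odd integers,
we have $X_\ep(t+i\pi j)=i^jX_{\ep'}(t)$ and
\begin{align}
F_\ep(t+i\pi j)&=F_{\ep'}(t)+\frac{i\pi jt}2-\frac{\pi^2j^2}4,
\label{eq:sF}\\
G_\ep(t+i\pi j)&=G_{\ep'}(t)+\frac{ij}{2\pi}F_{\ep'}(t)-\frac{j^2t}8
-\frac{i\pi j^3}{24}.
\label{eq:sG}
\end{align}
To check \eqref{eq:sG}, note that the two sides have equal derivatives and that
their difference tends to zero as $t\to+\infty$. For $j=2dm$ it follows that
\begin{equation}
J(t+2\pi idm)=J(t)+i\pi m\xi(t)-\frac{m^2t}2-\frac{i\pi d(m^3-m)}3.
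\label{eq:sJ}
\end{equation}
As $m^3-m$ is divisible by $6$, the choice $m=2n$ gives the second equality in
\eqref{eq:main}. In particular, $\Theta$ has the period $4\pi id$.

Next we describe $F_\ep$ near $t=0$.

\begin{lemma}\label{inv}
Put $Q=e^{-\pi^2/(2t)}$. For $t>0$,
\[
F_\ep(t)=t\,h_\ep(Q)-\Li_2(\ep),
\]
where $h_\ep$ is analytic in the unit disc, $h_+$ is even and
$h_-(Q)=8Q/\pi+O(Q^3)$. Moreover, $F_\ep'(t)>0$.
\end{lemma}

\begin{proof}
Differentiate twice at $u=0$ the classical expansion
\[
\frac{2K}\pi\frac{\dn(2Ku/\pi)}{\cn(2Ku/\pi)}
=\frac1{\cos u}+4\sum_{n=1}^\infty\chi(n)\frac{q^n}{1-q^n}\cos nu.
\]
This gives $1-4\sum\chi(n)n^2q^n(1-q^n)^{-1}=\theta_3(q)^2\theta_4(q)^4$.
Therefore
\begin{equation}
F_\ep''(t)=\tfrac12\theta_3(\ep q)^2\theta_4(\ep q)^4>0.
\label{eq:F2}
\end{equation}
By Jacobi's imaginary transformation,
\begin{align*}
2(t/\pi)^3F_+''&=\theta_3(Q^2)^2\theta_2(Q^2)^4=16Q^2+\cdots,\\
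2(t/\pi)^3F_-''&=\theta_2(Q^2)^2\theta_3(Q^2)^4=4Q+\cdots.
\end{align*}
The first series is even and the second one is odd. Since
$(tQ^n)''=\pi^4n^2Q^n/(4t^3)$, we obtain the required formula up to an additive
constant, with $h_\ep(0)$ not yet determined.

Now let $t\to0$ in \eqref{eq:FI}. Then $K'\to\pi/2$, the integral $I\geq0$ stays
bounded, and $I\to0$ if $\ep=-1$. So the additive constant is zero,
$h_+(0)\geq0$ and $h_-(0)=0$. Finally, $F_\ep'(+0)=h_\ep(0)\geq0$, and
\eqref{eq:F2} shows that $F_\ep'>0$.
\end{proof}

In particular, $\xi(t)$ increases on $\R_+$ to $+\infty$. Its initial value
$\xi(+0)$ is $0$, $-1/2$, $-1/4$ in the cases I, II, III. Hence the numbers
$t_n$, $n\geq0$, are well defined, and they are all the positive solutions of
$\xi(t)\in1/2+\Z$. We put $\kappa_n=\kappa(t_n)$.

\medskip

{\bf 4.2.}
The modular function $k^2=\theta_2^4/\theta_3^4$ is a universal covering of
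$\C\setminus\{0,1\}$ by the half-plane $\Re t>0$. It follows from \eqref{eq:Xk}
that $t\mapsto\kappa(t)$ is a universal covering of
\[
\Omega=\{\kappa\in\C:\ \kappa\neq0,\ \kappa^{2d}\neq16\ep\}.
\]
So $\Theta$ is a priori a multivalued analytic function on $\Omega$. We need the
identity
\begin{equation}
G_-(+0)=\zeta(3)/(2\pi^2),
\label{eq:zeta}
\end{equation}
proved in the Appendix. It serves only to fix the constant $A$.

\begin{proposition}\label{entire}
The function $\Theta$ is an entire function of $\kappa$. Moreover,
$\Theta(0)=1$, and $\Theta'(0)$ equals $1/8$, $1/(4\pi)$, $1/4$ in the cases
{\rm I, II, III}.
\end{proposition}

\begin{proof}
For large $\Re t$, the function $\kappa=e^{t/(2d)}(1+O(q))$ is univalent in the
variable $e^{t/(2d)}$. By periodicity, $\Theta$ is thus single-valued near
$\kappa=\infty$.

The half-line $t=s+i\pi j$, $s>0$, is mapped onto the ray
$\kappa=e^{i\pi j/(2d)}X_{\ep'}(s)^{1/d}$. This ray joins $\infty$ to a nonzero
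puncture of $\Omega$ if $\ep'=1$, and to $\kappa=0$ if $\ep'=-1$. For the values
of $j$ in the table below we get disjoint rays, one for each puncture. Loops
that go along these rays and around their ends generate the fundamental group of
$\Omega$. It is therefore enough to show that $\Theta$, continued along each
ray, is analytic in $\kappa$ at its end.

Put $Q=e^{-\pi^2/(2s)}$. By \eqref{eq:sF} and Lemma~\ref{inv},
$\xi(t)=\beta+s\gamma(Q)$, where
\[
\gamma(Q)=\frac{h_{\ep'}(Q)+i\pi j/2}{d\pi^2},\qquad
\beta=B-\frac d3-\frac1d\Big(\frac{j^2}4+\frac{\Li_2(\ep')}{\pi^2}\Big).
\]
The values of $\beta$ are as follows:
\[
\begin{array}{c|c|c}
 &\text{end at }\kappa=0&\text{ends at }\kappa\neq0\\ \hline
{\rm I}&j=0:\ \beta=0&j=\pm1:\ \beta=-\frac12\\
{\rm II}&j=1:\ \beta=-\frac12&j=0:\ \beta=-\frac12;\quad j=2:\ \beta=-\frac32\\
{\rm III}&j=0:\ \beta=-\frac14&j=\pm1:\ \beta=-\frac12;\quad
j=\pm3:\ \beta=-\frac32
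\end{array}
\]
Poisson's summation formula gives
\[
\vartheta(\xi,t)=\vartheta(\xi,s)=\Big(\frac\pi{2s}\Big)^{1/2}
e^{-\pi^2s\gamma^2/2}\sum_{m\in\beta+\Z}Q^{m^2}e^{-\pi^2m\gamma}.
\]
We also apply it to $\theta_4(q^2)=\vartheta(1/2,s)$. Further,
$d^{-2}G_\ep'=\pi^2\xi'^2/2$, so that
\[
\frac d{ds}\Big(\frac{G_\ep(t)}{d^2}-\frac{\pi^2s\gamma^2}2\Big)
=\frac{\pi^2s^2}2\Big(\frac{d\gamma}{ds}\Big)^2
=\frac{\pi^4}4Q\gamma'(Q)^2\frac{dQ}{ds}.
\]
Putting $C_j=\exp(A+d^{-2}G_\ep(i\pi j+0))$, we arrive at the representation
\begin{equation}
\Theta=C_j\kappa^B\exp\Big(\frac{\pi^4}4\int_0^Qu\gamma'(u)^2du\Big)
\frac{\sum_{m\in\beta+\Z}Q^{m^2}e^{-\pi^2m\gamma(Q)}}
{\sum_{m\in1/2+\Z}Q^{m^2}}.
\label{eq:cusp}
\end{equation}
Jacobi's transformation also shows that
\begin{align*}
X_+(s)&=4\theta_3(Q^2)^2\theta_4(Q^2)^{-2}=4+32Q^2+\cdots,\\
X_-(s)&=4\theta_2(Q^2)^2\theta_4(Q^2)^{-2}=16Q\,(1+O(Q^2)).
\end{align*}

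At a nonzero puncture, $Q^2$ is a local coordinate. There $\gamma$ is even and
$\beta\in1/2+\Z$, so that $m^2-1/4$ is an even nonnegative integer in both sums.
Hence \eqref{eq:cusp} is analytic in $Q^2$.

It remains to consider $\kappa=0$. In case I we have $\kappa=16Q(1+O(Q^2))$ and
$\gamma=O(Q)$. The factor $\kappa^{1/4}$ cancels the factor $2Q^{1/4}$ of the
denominator. So \eqref{eq:cusp} is analytic in $Q$ and
\[
\Theta=C_0(1+2Q+O(Q^2))=C_0(1+\kappa/8+O(\kappa^2)).
\]
In case II we have $\kappa=16iQ(1+O(Q^2))$. Again \eqref{eq:cusp} is analytic in
$Q$, and
\[
\Theta=C_1\cosh\Big(\frac{i\pi}4+\frac{4Q}\pi\Big)+O(Q^2)
=2^{-1/2}C_1\Big(1+\frac\kappa{4\pi}+O(\kappa^2)\Big).
\]
In case III we have $\kappa=4Q^{1/2}(1+O(Q^2))$. The numerator is $Q^{1/16}$
times a power series $1+Q^{1/2}+O(Q)$ in $Q^{1/2}$. Since
$3/16+1/16=1/4$, the function \eqref{eq:cusp} is analytic in $Q^{1/2}$ and
\[
\Theta=2^{-1/4}C_0(1+\kappa/4+O(\kappa^2)).
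\]
Finally, $F_-(+0)=\pi^2/12$, so that $G_+(i\pi+0)=G_-(+0)$ by \eqref{eq:sG}. In
view of \eqref{eq:zeta} and the definition of $A$, we get $\Theta(0)=1$ in all
three cases.
\end{proof}

{\bf 4.3.}
Now we locate the zeros of $\Theta$.

\begin{proposition}\label{zeros}
We have $\Theta(\kappa)=\prod_{n=0}^\infty(1+\kappa/\kappa_n)$.
\end{proposition}

\begin{proof}
We use the triple product
\begin{equation}
\vartheta(\xi,t)=\prod_{n=1}^\infty(1-q^{4n})(1+q^{4n-2}e^{2\pi i\xi})
(1+q^{4n-2}e^{-2\pi i\xi}).
\label{eq:triple}
\end{equation}
If $t=s+2\pi id$ with $s>0$, then $\kappa(t)=-\kappa(s)$. By \eqref{eq:sF},
$\xi(t)=\xi(s)+is/\pi-d$, and hence $q^2e^{-2\pi i\xi(t)}=e^{-2\pi i\xi(s)}$.
Therefore $\Theta(-\kappa_n)=0$ for all $n\geq0$.

Choose $s$ so that $\xi(s)=N$ is a large integer. The segment $t=s+i\eta$,
$|\eta|\leq2\pi d$, is mapped onto a Jordan curve close to the circle
$|\kappa|=e^{s/(2d)}$. This curve meets the negative half-line at $-\kappa(s)$
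and surrounds $-\kappa_0,\ldots,-\kappa_{N-1}$.

Since $\Re F_\ep'(t)>0$ on the segment, $\Im\xi(t)$ increases from $0$ to
$s/\pi$ as $\eta$ goes from $0$ to $2\pi d$. So on this half of the segment every
factor in \eqref{eq:triple} has the form $1+b$ with $|b|<1$. The only exception
is the factor $1+q^2e^{-2\pi i\xi}$ at $\eta=2\pi d$, which equals $2$. All
factors are positive at both ends. Hence $\vartheta$ does not vanish there, and
the increment of its argument is zero. By \eqref{eq:sJ}, the increment of
$\arg\Theta$ is $\Im J(s+2\pi id)=\pi N$. The other half of the segment gives
the same amount by complex conjugation.

Thus $\Theta$ has exactly $N$ zeros inside the curve. It follows that the points
$-\kappa_n$ are all its zeros and that they are simple. On the same curves
$\ln|\Theta|\leq Cs^3$, so $\Theta$ has order zero. The assertion now follows
from Hadamard's theorem and the equality $\Theta(0)=1$.
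\end{proof}

\section{The determinants}

We can now combine the results of the preceding sections.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{simple} and Proposition~\ref{quant}, the positive eigenvalues of
$H$ are simple and form a subset of $\{\kappa_n^{-1}:n\geq0\}$. On the other
hand, Propositions~\ref{zeros}, \ref{entire} and \ref{HH} show that
\[
\sum_{n=0}^\infty\kappa_n^{-1}=\Theta'(0)=\Tr H.
\]
Since $H\geq0$ and all terms of the series are positive, none of them can be
missing from the spectrum. Consequently,
\[
\det(1+\kappa\rho)=\det(1+\kappa H)=\prod_{n=0}^\infty(1+\kappa/\kappa_n)
=\Theta(\kappa).
\]
The second equality in \eqref{eq:main} was obtained in subs.~4.1.
\end{proof}

\begin{remark}
Formula \eqref{eq:cusp} generates all Taylor coefficients of the determinants.
Keeping one more term, we find that the coefficient of $\kappa^2$ is
\[
\frac1{32\pi^2},\qquad\frac1{128}-\frac1{16\pi^2},\qquad\frac1{16\pi}
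\]
in the cases I, II, III. These are the known values of the partition functions
for $N=2$; see \cite{HMO,CGM,GHM}.
\end{remark}

\appendix

\section{The normalizing constant}

According to \eqref{eq:G}, identity \eqref{eq:zeta} means that
\begin{equation}
\int_0^\infty\big(F_-'(t)^2-t^2/4\big)dt=-\zeta(3).
\label{eq:A1}
\end{equation}
We take $x=k'/k=X_-(t)/4\in\R_+$ as a new variable and put $\ell(x)=F_-'(t)$.
Then $\ell(0)=0$. As $x\to\infty$, both $\ell(x)$ and $t/2$ equal
$\ln4x+O(x^{-2})$. From \eqref{eq:F2} and the classical formula
$dt/dk=-\pi^2(2kk'^2K^2)^{-1}$ we obtain
\[
\ell'(x)=\frac{2kK}\pi
=\frac2\pi\int_0^{\pi/2}\frac{d\theta}{\sqrt{x^2+\cos^2\theta}}.
\]
Set $b(x)=t\ell'(x)=2kK'=\pi x^{-1}\ell'(1/x)$. Two beta integrals give, for
$0<\Re u<1$,
\begin{gather*}
m(u):=\int_0^\infty x^{u-1}\ell'(x)dx
=\frac{\Gamma(u/2)^2\Gamma((1-u)/2)}{2\pi\Gamma((1+u)/2)},\\
\int_0^\infty x^{-u}b(x)dx=\pi m(u).
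\end{gather*}
The function $m$ decays exponentially on vertical lines. We invert the Mellin
transform, integrate in $x$ and move the contour across $u=1$. The residue there
is the leading term $\ln4x$ of $\ell$, so that
\[
\ell(x)-\ln4x=\frac1{2\pi i}\int_{\Re u=3/2}m(u)\frac{x^{1-u}}{1-u}du.
\]
The reflection formula yields $m(u)m(u-1)=2(u-1)^{-2}(\sin\pi u)^{-1}$. Using
Fubini's theorem and closing the contour to the right, we find that
\begin{equation}
\int_0^\infty(\ell(x)-\ln4x)b(x)dx
=\frac1{2\pi i}\int_{\Re u=3/2}\frac{2\pi\,du}{(1-u)^3\sin\pi u}
=\frac32\zeta(3).
\label{eq:A2}
\end{equation}

Next, the Taylor series of $\ln\Gamma$ at the points $1$ and $1/2$ show that, as
$u\to+0$,
\[
\int_0^\infty(4x)^{-u}b(x)dx=4^{-u}\pi m(u)
=\frac2{u^2}+\frac{\zeta(2)}2+\zeta(3)u+O(u^2).
\]
We differentiate this Laurent expansion in $u$. Since
$b(x)=2x^{-1}\ln4x+O(x^{-3}\ln x)$ as $x\to\infty$, and
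$\int_{1/4}^\infty(4x)^{-u}2x^{-1}\ln^24x\,dx=4u^{-3}$, it follows that
\begin{equation}
\int_0^Yb(x)\ln4x\,dx=\frac23\ln^34Y-\zeta(3)+o(1),\qquad Y\to\infty.
\label{eq:A3}
\end{equation}
Let $x=Y$ correspond to $t=\tau$. Integrating by parts and adding \eqref{eq:A2}
and \eqref{eq:A3}, we get
\begin{align*}
\int_0^\tau\Big(F_-'(t)^2-\frac{t^2}4\Big)dt
&=\tau\ell(Y)^2-\frac{\tau^3}{12}-2\int_0^Y\ell(x)b(x)dx\\
&=\frac{\tau^3}6-\frac43\ln^34Y-\zeta(3)+o(1).
\end{align*}
The first two terms cancel up to $o(1)$ because $\ln4Y=\tau/2+O(e^{-\tau})$.
This proves \eqref{eq:A1}.

\end{document}
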